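\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{A Counterexample to the Humphreys--Verma Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We exhibit a projective indecomposable module for the Frobenius kernel of $E_6$, in characteristic $2$, which does not extend to the algebraic group. This disproves the Humphreys--Verma conjecture. We also prove that Donkin's tilting module conjecture fails for special linear groups of large rank in every positive characteristic.
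\end{abstract}

\section{Introduction}

Let $G$ be a simply connected semisimple group over an algebraically closed field $\kk$ of characteristic $p>0$, with Coxeter number $h$ and first Frobenius kernel $G_1$. For a restricted weight $\lambda$, write $L(\lambda)$ for the simple module and $Q(\lambda)$ for its projective cover over $G_1$. The characters of the $L(\lambda)$ and of the $Q(\lambda)$ determine one another. When $p$ is large enough, Riche and Williamson read off the latter from the $p$-canonical basis of the spherical module \cite{RW21}, and Fell has constructed a diagrammatic category in which that basis can be computed \cite{Fell}.

What the $p$-canonical basis records directly is the characters of the indecomposable tilting modules $T(\mu)$ \cite{RW22}. The passage to simple modules uses the second of the following two conjectures, which refines the first.
\begin{itemize}
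\item \textit{The Humphreys--Verma conjecture} (1973, \cite{HV}): every $Q(\lambda)$ extends to a $G$-module.
\item \textit{Donkin's tilting module conjecture} (1990, see \cite{Don}): $T(2(p-1)\rho+w_0\lambda)$ restricts to $Q(\lambda)$.
\end{itemize}

We prove two theorems. The first says that $Q(\lambda)$ need not be a $G$-module at all. Fundamental weights are numbered as in Bourbaki.

\begin{thm}\label{main1}
Let $p=2$ and let $G$ be of type $E_6$. Then $Q(\omega_1+\omega_2+\omega_6)$ does not extend to a $G$-module.
\end{thm}

The second concerns type $A$ and all primes. Let $\St=L((p-1)\rho)$ be the Steinberg module.

\begin{thm}\label{main2}
Let $N\geq 6p-2$ if $p$ is odd, and $N\geq 22$ if $p=2$. Then $SL_N$ has a restricted weight $\lambda$ such that $\St\otimes L(\lambda)$ has no good filtration. In particular, the tilting module conjecture fails for $SL_N$.
\end{thm}

\subsection{Lifting projective modules}

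Ballard \cite{Bal} lifted the $Q(\lambda)$ to $G$ for $p\geq 3h-3$, and Jantzen \cite{Jan80} did so for $p\geq 2h-2$. Bendel, Nakano, Pillen and Sobaje proved both conjectures for $p\geq 2h-4$ \cite{BNPS3}. They also found the first counterexample to the tilting module conjecture \cite{BNPS1}, and then counterexamples in every type other than $A_n$ and $B_2$, in characteristic $2$ or $3$ \cite{BNPS2}. Their examples show that one particular $G$-module is too large to be $Q(\lambda)$, which leaves open whether another will do. To our knowledge, no counterexample was known to the Humphreys--Verma conjecture, to the tilting module conjecture in type $A$ or for $p\geq5$, or to the assertion that $\St\otimes L(\lambda)$ has a good filtration. This last assertion is one direction of Donkin's $(p,1)$-filtration conjecture \cite{KN}. The other direction was disproved in \cite{BNPS1}.

Our obstruction comes from the Shapovalov form of a parabolic baby Verma module, one level below the top. The form is a two-term complex, and we show that a lift of a projective module forces a Yoneda class of this complex to vanish. We then identify the complex with multiplication by a divisor on the cohomology of a toric variety. In type $E_6$ the offending piece is the coboundary map of the complete graph on six vertices.

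The identification combines the Arakawa--Suzuki functor \cite{AS} with the geometric realization of KLR algebras \cite{VV}. The symmetric group action which appears is that of imaginary Schur--Weyl duality \cite{KM} and, geometrically, Tymoczko's action on Hessenberg varieties \cite{Tym}. The idea of detecting modular phenomena through Chern classes on a smooth fibre is Williamson's \cite{Wil}.

\subsection{Structure of this paper}
\begin{itemize}
\item Chapter \ref{background}: We recall Frobenius kernels and the translation functors of $GL_n$.
\item Chapter \ref{level}: We compute the Shapovalov form in level one and derive the obstruction to lifting.
\item Chapter \ref{model}: We describe certain multiplicity spaces as cohomology rings.
\item Chapter \ref{E6}: We prove Theorem \ref{main1}.
\item Chapter \ref{typeA}: We prove the first assertion of Theorem \ref{main2}.
\item Chapter \ref{consequences}: We deduce the second assertion and pass to other groups.
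\end{itemize}

\section{Frobenius Kernels and Translation Functors}\label{background}

\subsection{Frobenius kernels}

We follow \cite{Jan}. From now on, $G$ may be any reductive group with simply connected derived group, and $T$ is a maximal torus. We write $\hat L(\mu)$ and $\hat Q(\mu)$ for the simple $G_1T$-module of highest weight $\mu$ and its projective cover. The following facts are in \cite[II.3, II.4, II.10, II.11, II.E]{Jan}.
\begin{itemize}
\item[(F1)] The functor $\cS(X):=\Hom_{G_1}(\St,X)^{(-1)}$ is exact and sends tilting modules to tilting modules.
\item[(F2)] Tilting modules are closed under tensor products, summands and restriction to Levi subgroups. If $X$ has a Weyl filtration and $X'$ a good filtration, then $\Ext_G^{>0}(X,X')=0$.
\item[(F3)] For $X\neq0$ finite dimensional, there is a largest $d$ such that $\Ext^d_G(\Delta,X)\neq0$ for some Weyl module $\Delta$. This \textit{good filtration dimension} is zero exactly when $X$ has a good filtration.
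\item[(F4)] For $\lambda$ restricted, a projective $G_1T$-module of highest weight $2(p-1)\rho+w_0\lambda$ has $\hat Q(\lambda)$ as a summand.
\end{itemize}

We call a morphism $\phi$ \textit{split} if $\phi\psi\phi=\phi$ for some morphism $\psi$, or equivalently if its kernel and image are direct summands. This property is preserved by additive functors and passes to direct summands of $\phi$.

\subsection{Translation functors}

Let $G=GL_n$, with natural module $V$, and take $\rho=(n-1,\dots,1,0)$. For a $\mathfrak{gl}_n$-module $X$, the operator $\Omega=\sum_{a,b}E_{ab}\otimes E_{ba}$ acts on $X\otimes V$. For $i\in\Z/p$, let $F_iX$ be its generalized eigenspace for the eigenvalue $i+1-n$. The nilpotent part $y$ of $\Omega$ on $F_iX$ is called the \textit{dot}. For a word $\bi=i_1\cdots i_d$, put $F_\bi=F_{i_d}\cdots F_{i_1}$. We use three known results.
\begin{itemize}
\item[(T1)] \cite{BK2,Rou} The operators $\Omega$ and the flips make $X\otimes V^{\otimes d}=\bigoplus_\bi F_\bi X$ a module for the degenerate affine Hecke algebra. The same algebra of operators is generated by an action of the KLR algebra of the cyclic quiver $\Z/p$, with generators $e(\bi),y_r,\psi_r$. Here $y_r$ is the dot of the $r$-th functor.
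\item[(T2)] \cite{CR} Let $\Lambda_r$ be the symmetric polynomials in $y_1,\dots,y_r$. Then $F_i^rX\cong F_i^{(r)}X\otimes_{\Lambda_r}\kk[y_1,\dots,y_r]$, where the divided power $F_i^{(r)}X$ is the block component of $X\otimes\Lambda^rV$ lying in $F_i^rX$. It is also cut out of $F_i^rX$ by a nil-Hecke idempotent.
\item[(T3)] \cite{BK1}, \cite[Prop.~5.20]{CR} Mark row $a$ of a dominant weight $\lambda$ with $+$ if $\lambda_a-a+n\equiv i$, and with $-$ if $\lambda_a-a+n\equiv i+1$. Cancel pairs consisting of a $-$ above a $+$, and let $\varphi$ be the number of $+$ signs remaining. Then $\End_G(F_iL(\lambda))=\kk[y]/(y^\varphi)$.
\end{itemize}
For $\lambda=(p-1)\rho$ all rows satisfy $\lambda_a-a+n\equiv0$. So Pieri's rule gives $\St\otimes\Lambda^rV=F_0^{(r)}\St$.

\section{The First Level of a Simple Module}\label{level}

\subsection{The Shapovalov map}

Let $M\subset G$ be the Levi subgroup obtained by omitting one simple root $\alpha$. Let $\Phi_M$ be its root system and $U^\pm$ the unipotent radicals of the two parabolic subgroups. Fix a weight $\lambda$. The \textit{level} of a weight $\mu$ is the coefficient of $\alpha$ in $\lambda-\mu$, and $X[i]$ denotes the part of a module $X$ in level $i$.

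For an $M$-module $N$ in level $0$, let $Z(N)$ be the $G_1M$-module coinduced from $U_1^+M$, and let $Z'(N)$ be the one induced from $U_1^-M$. Both live in levels $\geq0$ and equal $N$ in level $0$. There is a unique map
\[ S:Z(N)\to Z'(N) \]
which is the identity in level $0$. If $\lambda$ is restricted and $N=L(\lambda)[0]$, then $N$ is the simple $M$-module of highest weight $\lambda$. In this case $\im S=L(\lambda)$, because $L(\lambda)$ is simple over $G_1$.

Let $\beta,\gamma$ run over the positive roots containing $\alpha$ once. In our examples the span of the root vectors $f_\beta$ is identified with the dual of the span of the $e_\beta$. Then $Z(N)[1]=Z'(N)[1]$, and
\begin{equation}\label{shap}
S[1](f_\gamma\otimes v)=\sum_\beta f_\beta\otimes[e_\beta,f_\gamma]v.
\end{equation}

\begin{lem}\label{shapA}
Let $G=GL_{m+n}$ and $M=GL_m\times GL_n$, with natural modules $V'$ and $V$. Let $N=N'\boxtimes N''$. Then $S[1]$ is the endomorphism $-(\Omega'+\Omega'')$ of $(N'\otimes V'^*)\boxtimes(N''\otimes V)$, where $\Omega'$ and $\Omega''$ are the operators $\sum E_{ab}\otimes E_{ba}$ on the two factors.
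\end{lem}

\begin{proof}
Substitute $[E_{a'b'},E_{ba}]=\delta_{bb'}E_{a'a}-\delta_{aa'}E_{bb'}$, where $a,a'\leq m<b,b'$, into \eqref{shap}.
\end{proof}

\begin{lem}\label{shapE}
Let $p=2$, let $G$ be of type $E_6$, and take $\alpha=\alpha_2$, so that the derived group of $M$ is $SL_6$. Let $\lambda=\rho-\omega_2$ and $N=L(\lambda)[0]$. Over $SL_6$, the map $S[1]$ is the endomorphism $y_1+y_2+y_3$ of $\St\otimes\Lambda^3V=F_0^{(3)}\St$.
\end{lem}

\begin{proof}
We have $N=\St$. The $f_\beta$ span $\Lambda^3V$ and are indexed by the $3$-subsets $I\subset\{1,\dots,6\}$. Signs are irrelevant in characteristic $2$. The bracket $[e_{I'},f_I]$ equals $E_{ba}$ if $I'$ is obtained from $I$ by replacing $b$ with $a$, and vanishes if $|I\cap I'|\leq1$. The coroot $[e_I,f_I]$ acts on $N$ as $\sum_{a\in I}E_{aa}$ plus a constant independent of $I$.

So $S[1]$ is $\sum E_{ab}\otimes E_{ba}$ up to a constant, and hence is $y_1+y_2+y_3$ up to a constant. This last constant is zero, because $\langle\lambda,\alpha_2^\vee\rangle=0$ gives $S[1]$ a kernel.
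\end{proof}

\subsection{The obstruction}

\begin{lem}\label{levi}
Suppose that $\hat Q(\sigma)$ extends to a $G_1M$-module $\tilde Q$, and let $i$ be the level of $\sigma$. Then the coinvariants $\tilde Q_{U_1^-}$ vanish in levels $>i$. The $M$-module $P:=\tilde Q_{U_1^-}[i]$ extends the projective indecomposable $M_1T$-module $\hat Q_M(\sigma)$.
\end{lem}

\begin{proof}
For an $M_1T$-module $X$ concentrated in a single level $j$, we have
\[ \dim\Hom_{M_1T}(\tilde Q_{U_1^-},X)=\dim\Hom_{G_1T}(\tilde Q,Z'(X))=[Z'(X):\hat L(\sigma)]. \]
This is zero if $j>i$, and is $[X:\hat L_M(\sigma)]$ if $j=i$.
\end{proof}

For an $M$-module on which $M_1$ acts trivially, a superscript $0$ denotes the summand with weights in $p\Z\Phi_M$.

\begin{prop}\label{formal}
Let $\lambda$ be restricted, let $N=L(\lambda)[0]$, and let $\sigma$ have level $1$. Suppose that $\hat Q(\sigma)$ extends to a $G_1M$-module. With $P$ as in Lemma \ref{levi}, put $\Psi=\Hom_{M_1}(P,-)^0$. Then the exact sequence
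\[ 0\to\Psi(\ker S[1])\to\Psi(Z(N)[1])\to\Psi(Z'(N)[1])\to\Psi(\coker S[1])\to0 \]
has zero class in $\Ext^2_{M/M_1}$.
\end{prop}

\begin{proof}
Consider three exact functors from $G_1M$-modules to $M/M_1$-modules:
\[ \Psi_G(X)=\Hom_{G_1}(\tilde Q,X)^0,\qquad \Psi_-(X)=\Hom_{U_1^-M_1}(\tilde Q,X)^0,\qquad \Psi_M(X)=\Psi(X[1]). \]
Their elements are level-preserving maps, and $\Psi_G\subset\Psi_-$.

The module $\tilde Q$ is free over $U_1^-$, on generators of level $\leq1$ by Lemma \ref{levi}. Its quotient by the $U_1^-$-submodule generated by the levels $\leq0$ is therefore freely generated by $P$. This gives a natural inclusion $\Psi_M\subset\Psi_-$.

Suppose that $X$ lives in levels $\geq1$. Every element of $\Psi_-(X)$ factors through the quotient just described, so $\Psi_M(X)=\Psi_-(X)$. Also $\Psi_G(X)=\Psi_-(X)$, since for $\gamma\in\Z\Phi_M$ we have
\[ [X:\hat L(\sigma+p\gamma)]=[X[1]:\hat L_M(\sigma+p\gamma)]. \]

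Apply the three functors to $0\to\ker S\to Z(N)\to Z'(N)\to\coker S\to0$. The outer terms live in levels $\geq1$, so the three resulting sequences have the same Yoneda class. The image of $S$ is the simple $G_1T$-module $L(\lambda)$, whose highest weight has level $0$. Hence $\Psi_G(S)=0$, and the class vanishes.
\end{proof}

\section{A Geometric Model for Multiplicity Spaces}\label{model}

In this chapter $G=GL_k$, $d=pk$ and $\one=(1,\dots,1)$. For a word $\bi$ of length $d$, put $\cE(\bi)=\cS(F_\bi\St)$. This is a tilting module, and the Weyl group acts on its weight space
\[ \cE(\bi)_\one=\Hom_{G_1T}(\St\otimes\det\nolimits^p,F_\bi\St). \]
For a complex variety $Y$, we write $A^j(Y)=H^{2j}(Y;\kk)$.

\subsection{Deformation}

Let $R=\kk[[z_1,\dots,z_k]]$. As in \cite{AJS}, consider finitely generated weight-graded $\mathfrak{gl}_k\otimes R$-modules on which $E_{ab}^p=0$ for $a\neq b$, and on which $E_{aa}$ acts by $\mu_a+z_a$ in weight $\mu$. Setting $z=0$ gives $G_1T$-modules. Let $Z_R(\mu)$ be the baby Verma module.

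If $\mu\equiv(p-1)\rho$ modulo $p$, then $Z_R(\mu)$ is projective. Indeed, its reduction is projective, projectives lift along with idempotents, and the lift is generated by a highest weight vector. This argument is valid for every $p$.

The functors $F_i$, their divided powers and their adjoints are defined on this category, and they preserve projectives. Hom spaces between projectives are free over $R$ and commute with setting $z=0$. So $\cE(\bi)_\one$ is the reduction of
\[ \cE_R(\bi):=\Hom\big(Z_R((p-1)\rho+p\one),\,F_\bi Z_R((p-1)\rho)\big). \]

\subsection{Flags of subrepresentations}

Let $s$ be a generic diagonal $k\times k$ complex matrix. Take the quiver representation with $U_0=\dots=U_{p-1}=\C^k$, with identity maps $U_{i+1}\to U_i$ for $0\leq i\leq p-2$, and with one further arrow $s:U_{p-1}\to U_0$. Let $Y_\bi$ be the variety of increasing complete flags of subrepresentations whose $r$-th subquotient lies at the vertex $i_r$. It is projective, and by generic smoothness it is smooth and of pure dimension.

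The torus $\TT=(\C^*)^k$ acts on $Y_\bi$. We let $z_l$ be the weight of the dual of the $l$-th coordinate line. Think of the $l$-th coordinates as a \textit{row} with residues $0,1,\dots,p-1$. The fixed points of $Y_\bi$ are then the shuffles of the $k$ rows which have residue sequence $\bi$. We regard equivariant classes as functions on the fixed points.

The KLR algebra acts on $\mathcal H=\bigoplus_\bi A^*_\TT(Y_\bi)$ by convolution \cite{VV}. The generator $y_r$ multiplies by the Chern class of the dual of the $r$-th subquotient, and $\psi_r$ acts, up to sign, by pulling back and pushing forward. These operators are defined over $\Z$, and the integral cohomology is torsion free, so the relations hold over $\kk$. The action is graded once each summand is shifted by $\dim Y_\bi$.

\begin{prop}\label{geom}
\begin{enumerate}
\item[(a)] There is an isomorphism of KLR modules $\bigoplus_\bi\cE_R(\bi)\cong R\otimes_{\kk[z]}\mathcal H$. In particular $\cE(\bi)_\one\cong A^*(Y_\bi)$.
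\item[(b)] Permuting the rows and the variables $z_l$ defines a graded action of $S_k$ on $\mathcal H$, which commutes with the KLR algebra.
\item[(c)] On $\bigoplus_\bi A^*(Y_\bi)$, this action and the action of the Weyl group generate the same algebra. Both group algebras map isomorphically onto it.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\bi_0=(0,1,\dots,p-1)^k$. Let $\mathcal M$ be the graded KLR module over $\kk[z]$ induced from a vector $v$ of word $\bi_0$, subject to $y_rv=z_lv$ for $r$ in the $l$-th row and $\psi_rv=0$ for $p\nmid r$. It has a basis $\psi_wv$ indexed by the shuffles $w$. We compare both sides of (a) with $\mathcal M$.

Put $X=Z_R((p-1)\rho)\otimes V^{\otimes d}$ and $\mu=(p-1)\rho+p\one$. The space $\bigoplus_\bi\cE_R(\bi)$ consists of the singular vectors of weight $\mu$ in $X$. It maps to the weight $\mu$ part of the coinvariants $X/\mathfrak n^-X$, which is $R\otimes(V^{\otimes d})_{p\one}$. This map is bijective at $z=0$, since $\St\otimes\det^p$ is simple, projective and injective over $G_1T$. So it is bijective.

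The coinvariants are generated under the flips by the class of $v^+\otimes v_1^{\otimes p}\otimes\dots\otimes v_k^{\otimes p}$, where $v^+$ is the highest weight vector and $v_1,\dots,v_k$ is the basis of $V$. Flips within a row fix this class. Moving lowering operators off $v^+$, as in \cite{AS}, shows that the $r$-th operator $\Omega$ acts on it by $z_l+i+1-k$, where $r=(l-1)p+i+1$ and $0\leq i<p$. The class therefore satisfies the relations of $v$. We obtain a surjection $R\otimes\mathcal M\to\bigoplus_\bi\cE_R(\bi)$ between free modules of equal rank, which must be an isomorphism.

Next, $Y_{\bi_0}$ consists of $k!$ points. The variety obtained by exchanging two adjacent letters within a row of $\bi_0$ is empty. So there is a graded map $\mathcal M\to\mathcal H$ sending $v$ to the class of the point where the rows are in their natural order.

If positions $r$ and $r+1$ of a shuffle $t$ belong to different rows, then $\psi_r$ sends the delta function at $t$ to a nonzero multiple of the delta function at $s_rt$, plus a multiple of the one at $t$. The images of the $\psi_wv$ are thus triangular with respect to the fixed points. Hence the determinant of $\mathcal M\to\mathcal H$ is a nonzero homogeneous polynomial.

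The degrees in a homogeneous basis of $\mathcal H$ sum to zero, by Poincar\'e duality. The same holds for $\mathcal M$. Indeed, reversing the row labels of a shuffle changes, for every pair of boxes in different rows, whether they cross. The crossings between two entire rows have total degree zero, because the entries of the Cartan matrix sum to zero. So the determinant is a nonzero constant, which proves (a).

For (b), permuting rows commutes with the fixed point formulas for $y_r$ and $\psi_r$. It preserves $A^*_\TT(Y_{\bi_0})$, which generates $\mathcal H$.

For (c), the KLR module $\bigoplus_\bi A^*(Y_\bi)$ is generated by one vector in the $k!$-dimensional space $A^*(Y_{\bi_0})$. Its endomorphism algebra thus has dimension at most $k!$, and it suffices to see that both group algebras act faithfully. The geometric action on $A^*(Y_{\bi_0})$ is the regular representation. Pieri's rule gives $F_{p-1}\cdots F_0\St=\St\otimes V^{(1)}$, and the $F_i$ commute with tensoring by Frobenius twists. So $\cE(\bi_0)=V^{\otimes k}$, and its $\one$-weight space is the regular representation of the Weyl group.
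\end{proof}

From now on we identify the two group algebras by (c), and ``$S_k$-module'' refers to the geometric group. Applying nil-Hecke idempotents extends the proposition to words with divided powers, for which $Y_\bi$ is the corresponding variety of partial flags.

\subsection{A toric variety}

Let $k\geq6$ and consider the word
\begin{equation}\label{word}
0^{(3)}\,1^{(2)}\cdots(p-1)^{(2)}\;0^{(k-3)}\,1^{(k-2)}\cdots(p-1)^{(k-2)}.
\end{equation}
Its variety is the Hessenberg variety (see \cite{DPS})
\[ Y=\{V_2\subset V_3\subset\C^k\mid sV_2\subset V_3\}, \]
of dimension $k-1$. The dots $y_1,y_2,y_3$ are the Chern roots of $V_3^*$.

The fixed points of $Y$ are the pairs $(I,l)$ with $|I|=2$ and $l\notin I$, where $V_2$ is spanned by the coordinates in $I$ and $V_3$ by those in $I\cup\{l\}$. The tangent weights at $(I,l)$ are $z_i-z_l$ for $i\in I$, and $z_l-z_i$ for $i\notin I\cup\{l\}$. They form a basis of the root lattice, and the corresponding invariant curves connect all the fixed points. So $Y$ is a smooth toric variety. The line bundle $\det V_2^*\otimes\det V_3^*$ gives it the polytope $\{x\in[0,2]^k\mid\sum x_i=5\}$.

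Let $u=c_1((V_3/V_2)^*)$, whose value at $(I,l)$ is $z_l$. Let $D_i$ be the divisor of the facet $x_i=2$, whose value is $z_i-z_l$ if $i\in I$ and zero otherwise. The facet $x_i=0$ then has class $u+D_i-z_i$. The standard presentation of the cohomology of a toric variety \cite[\S5.2]{Ful} becomes
\begin{equation}\label{ring}
A^*(Y)=\kk[u,D_1,\dots,D_k]\Big/\Big(D_i(u+D_i),\ \ D_iD_jD_l,\ \ \prod_{i\in J}(u+D_i)\Big),
\end{equation}
where $i,j,l$ are distinct and $|J|=k-2$. The group $S_k$ fixes $u$ and permutes the $D_i$. Put $D=\sum_iD_i$. Evaluating at the fixed points shows that
\begin{equation}\label{chern}
c(V_3^*)=(1+u)^3\prod_i\frac{1+u+D_i}{1+u},\qquad\text{and so}\qquad y_1+y_2+y_3=3u+D.
\end{equation}

For a polynomial $f$ in $u$ and the $D_i$, let $f(I)$ be its value at $u=1$, with $D_i=-1$ for $i\in I$ and $D_i=0$ otherwise. If $f$ has degree $k-1$, then
\begin{equation}\label{integral}
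\int_Yf=\sum_{|I|\leq2}(-1)^{|I|}f(I).
\end{equation}
To check this, note that the right side kills multiples of the first two types of relation in \eqref{ring}. It kills a linear form times a relation of the third type, since the second difference of an affine function vanishes. Finally, it takes the value $1$ on the point class $D_1D_2\prod_{i\geq4}(u+D_i)$.

By \eqref{chern}, substituting $I$ into a symmetric polynomial in $y_1,y_2,y_3$ amounts to setting $|I|$ of the variables to $0$ and the rest to $1$.

\begin{lem}\label{positive}
Let $\phi$ be a homogeneous endomorphism of $A^*_\TT(Y)$ which is linear over $\kk[z]$ and over $\Lambda_3$. If $\deg\phi\leq0$, then $\phi$ is a scalar.
\end{lem}

\begin{proof}
Label the fixed point $(I,l)$ by $[J,l]$, where $J=I\cup\{l\}$. Over $\kk(z)$, the algebra $\Lambda_3$ separates the different $J$. So $\phi$ is given by a $3\times3$ matrix $(\phi_{il})_{i,l\in J}$ for each $J$. Fix $J$ and $i\neq l$ in $J$.

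Among the three points with this $J$, the class $\prod_{j\in J\setminus l}(u-z_j)$ is nonzero only at $[J,l]$. Applying $\phi$ shows that
\[ g:=\phi_{il}\prod_{j\in J\setminus l}(z_l-z_j) \]
is a polynomial, of degree $\deg\phi+2\leq2$.

Now apply $\phi$ to the class of the point $[J,l]$. The result vanishes at all points with a different $J$, and its value at $[J,i]$ is $\pm g\prod_{j\notin J}(z_l-z_j)$. For each $j\notin J$, an invariant curve of weight $z_i-z_j$ joins $[J,i]$ to a point with a different $J$. So this value is divisible by $z_i-z_j$, and hence so is $g$. There are $k-3\geq3$ such factors, which forces $g=0$.

Thus $\phi$ is diagonal, and so it is multiplication by $\phi(1)$. This class has degree $\leq0$, so it is a scalar.
\end{proof}

\section{The Counterexample in Type $E_6$}\label{E6}

In this chapter $p=2$ and $k=6$. We first work with $GL_6$. Put
\[ B=F_0^{(3)}\St,\qquad y=y_1+y_2+y_3\in\End(B),\qquad\Theta=F_1^{(4)}F_0^{(3)}F_1^{(2)}. \]
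Let $\Theta^*$ be the left adjoint of $\Theta$, and put $Q=\Theta^*(\St\otimes\det^2)$ and $\cE=\cS(\Theta B)$. By Proposition \ref{geom} for the word \eqref{word},
\[ \cE_\one=\Hom_{G_1T}(Q,B)=A^*(Y), \]
and $y$ acts as multiplication by $u+D$. We abbreviate $A^j=A^j(Y)$.

\subsection{The multiplicity space}

\begin{lem}\label{complex}
Let $\kk^6$ denote the permutation module of $S_6$. On $A^*$, the operator $y$ has kernel $0$ in degree $0$ and $\kk D$ in degree $1$. Its cokernel is $\kk^6$ in degree $3$, $\kk$ in degree $4$, and $0$ in degree $5$.
\end{lem}

\begin{proof}
By \eqref{ring}, for $j\leq3$ the space $A^j$ has a basis consisting of those of the monomials $u^j$, $u^{j-1}D_a$ and $u^{j-2}D_aD_b$ ($a<b$) which are defined. We have
\[ y\cdot u^j=u^{j+1}+u^jD,\qquad y\cdot D_a=\sum_{b\neq a}D_aD_b,\qquad y\cdot D_aD_b=uD_aD_b. \]
The middle formula is the coboundary map of the complete graph, whose kernel is $\kk D$. This gives the two kernels. In degree $3$, the image is spanned by $u^3+u^2D$ and the $uD_aD_b$, and the $u^2D_a$ span a complement. By Poincar\'e duality, the cokernels in degrees $4$ and $5$ are dual to the kernels in degrees $1$ and $0$.
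\end{proof}

Let $\mathcal P$ be the category of polynomial $GL_6$-modules whose composition factors have highest weight $(2^2,1^2)$, $(2,1^4)$ or $(1^6)$. We identify these modules with their restrictions to $SL_6$, so that $\det$ becomes $\kk$.

The three partitions are restricted, so the three simple modules have nonzero $\one$-weight space \cite[\S6.4]{Green}. It follows that the Schur functor $X\mapsto X_\one$ is exact and fully faithful on $\mathcal P$, and that it identifies the submodules of $X$ with those of $X_\one$.

The module $\cE$ lies in $\mathcal P$. Indeed, the Weyl factors of $\Theta B$ arise from $\rho$ by adding four vertical strips, the second of which has two boxes. So no row gains more than four boxes, and at most two rows gain four. Since $\cE$ is tilting, we conclude:
\begin{equation}\label{summands}
\text{if $X\in\mathcal P$ and $X_\one$ is isomorphic to a summand of $A^*$, then $X$ is tilting.}
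\end{equation}
This applies when $X_\one$ is $A^j$, $\kk^6$ or $\kk$.

Let $\theta=(4,3,3,3,3,2)$, which restricts to the highest root of $SL_6$.

\begin{lem}\label{pim}
Every element of $\End_{G_1T}(Q)$ acts on $A^*$ as a scalar plus an operator which strictly raises degree. Moreover, $Q=\hat Q(\theta)\oplus Q'$ with $\Hom_{G_1T}(Q',B)=0$.
\end{lem}

\begin{proof}
The module $Q$ is the reduction of a projective $Q_R$, and each of its endomorphisms lifts to $Q_R$. The lift acts on $R\otimes A^*_\TT(Y)$ and commutes with $R$ and $\Lambda_3$. Applying Lemma \ref{positive} to its homogeneous components proves the first claim. In particular every idempotent acts on $A^*$ as $0$ or $1$. So in a decomposition of $Q$ into indecomposables, exactly one summand has a nonzero map to $B$.

Now $Q$ is a summand of $\St\otimes\det^2\otimes(\Lambda^4V\otimes\Lambda^3V\otimes\Lambda^2V)^*$. It contains the highest weight $(7,6,4,2,0,-1)$ of this module, since removing boxes from the lowest four, three and two rows uses the residues $1$, $0$ and $1$. By (F4), $\hat Q(\theta)$ is a summand of $Q$.

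Finally, $B$ has a Weyl factor of highest weight $(6,5,3,3,1,0)=\theta+2\nu$, where $\nu=(1,1,0,0,-1,-1)$. So it has the composition factor $L(\theta)\otimes L(\nu)^{(1)}$. As $L(\nu)$ has a nonzero zero weight space, $\hat Q(\theta)$ has a nonzero map to $B$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

Let $G$, $M$ and $\lambda$ be as in Lemma \ref{shapE}. Suppose that $Q(\omega_1+\omega_2+\omega_6)$ extends to $G$. Twisting by the character $2\omega_2$ of $M$ gives a $G_1M$-module extending $\hat Q(\sigma)$, where
\[ \sigma=\omega_1+3\omega_2+\omega_6=\lambda-\alpha_2-2\alpha_1-4\alpha_3-5\alpha_4-4\alpha_5-2\alpha_6. \]
This weight has level $1$, and it restricts to $\theta$ on $SL_6$. Proposition \ref{formal} and Lemma \ref{shapE} provide an $SL_6$-module $P$ extending $\hat Q(\theta)$ with the following property. If $X=\Psi(B)^{(-1)}$, then the sequence
\begin{equation}\label{four}
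0\to\ker y\to X\xrightarrow{\ y\ }X\to\coker y\to0
\end{equation}
has zero class in $\Ext^2_{SL_6}$.

We know nothing about which extension of $\hat Q(\theta)$ the module $P$ is, so we must first compare $X$ with $\cE$. Since $\hat Q(\theta)$ is a summand of $Q$, every weight of $X$ is a weight of $\cE$. Thus $X\in\mathcal P$.

Choose maps $\iota:P\to Q$ and $\pi:Q\to P$, equivariant for the Frobenius kernel and the torus, with $\pi\iota=1$. By Lemma \ref{pim}, $f\mapsto f\pi$ identifies $X_\one$ with $A^*$, compatibly with $y$. For $w$ in the normalizer of the torus, we have
\[ (wfw^{-1})\pi=\big(w(f\pi)w^{-1}\big)\circ(w\iota w^{-1}\pi). \]
So the action of $w$ on $X_\one$ differs from its action on $\cE_\one$ by an endomorphism of $Q$, which acts as a scalar plus terms raising degree. These scalars form a character of the Weyl group, which is trivial since $p=2$.

Therefore $X$ has a filtration by submodules $X^{\geq j}$, with $(X^{\geq j})_\one=A^{\geq j}$, and the Schur functor sends its sections to the $S_6$-modules $A^j$. By \eqref{summands} the sections are tilting, and so
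\begin{equation}\label{van1}
\Ext^1(X,\kk)=0.
\end{equation}
Similarly, by Lemma \ref{complex}, the module $X/yX^{\geq2}$ has a filtration whose sections correspond to $A^0$, $A^1$, $A^2$, $\kk^6$ and $\kk$. Hence
\begin{equation}\label{van2}
\Ext^1(X/yX^{\geq2},\kk)=0.
\end{equation}

By Lemma \ref{complex}, the quotient of $\ker y$ by $\ker y\cap X^{\geq2}$ is the trivial module, spanned by the image of $D$. Let $f:\ker y\to\kk$ be the quotient map.

Since the class of \eqref{four} vanishes, the class of $X$ in $\Ext^1(\im y,\ker y)$ is the restriction of a class in $\Ext^1(X,\ker y)$. Its pushforward along $f$ is therefore zero, by \eqref{van1}. This means that $f$ extends to a homomorphism $f:X\to\kk$.

On $X^{\geq2}$, the map $f$ kills the kernel of $y$. So it equals $g\circ y$ there, for some $g:yX^{\geq2}\to\kk$. By \eqref{van2}, $g$ extends to $X$. The homomorphism $f-g\circ y$ vanishes on $X^{\geq2}$ and agrees with $f$ on $\ker y$. It thus induces an $S_6$-invariant functional on $A^1$ which is nonzero on $D$.

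But an invariant functional takes the same value on each of $D_1,\dots,D_6$, so it vanishes on their sum. This contradiction proves the theorem. \hfill$\square$

\section{Special Linear Groups}\label{typeA}

Let $q=p$ if $p$ is odd and $q=4$ if $p=2$. Let $N\geq6q-2$. Throughout this chapter we suppose, for a contradiction, that $\St\otimes L(\lambda)$ has a good filtration for every restricted weight $\lambda$ of $GL_N$. Being contravariantly self-dual, these modules are then tilting.

The Steinberg module of a Levi subgroup $M$ is, up to a character, a summand of $\St|_M$. By (F2), $\St_M\otimes X$ is tilting whenever $X$ is a summand of $L(\lambda)|_M$. In particular our assumption also holds for $GL_r$ when $r\leq N$.

We call an endomorphism $\phi$ of $X$ \textit{$\St$-split} if $1\otimes\phi$ is split on $\St\otimes X$. This property passes to direct summands of restrictions to Levi subgroups.

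\subsection{Doubling}

\begin{lem}\label{double}
Let $X$ be a tilting module for a reductive group $H$, and let $y$ be a nilpotent endomorphism of $X$. If the image of $y\otimes1+1\otimes y$ on $X\boxtimes X$ is tilting for $H\times H$, then $y$ is split.
\end{lem}

\begin{proof}
Let $K$ be the kernel of $y\otimes1+1\otimes y$. By hypothesis, its good filtration dimension is at most $1$. Put
\[ K_j=\ker y^j,\qquad N_j=K_j/K_{j-1},\qquad X_j=N_j/yN_{j+1}. \]
The map $y:N_{j+1}\to N_j$ is injective, and $X_j$ is the multiplicity space of the Jordan block of size $j$. Let $\pi:K_j\to X_j$ be the projection.

We first show that $\pi\boxtimes\pi$ factors through $K$. Give $X^*$ the operator $-y^*$, so that $K=\Hom_{\kk[y]}(X^*,X)$. The pairing $(\xi,v)\mapsto\xi(y^{j-1}v)$ identifies $(X^*)_j$ with $(X_j)^*$. Passing to multiplicity spaces therefore gives an equivariant map $K\to X_j\boxtimes X_j$. Its composite with
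\[ K_j\boxtimes K_j\to K,\qquad v\otimes v'\mapsto\sum_{i=0}^{j-1}(-1)^iy^iv\otimes y^{j-1-i}v' \]
is $\pm\pi\boxtimes\pi$.

Let $d$ be the largest good filtration dimension of the $K_j$, and suppose that $d\geq1$. The $N_j$ have good filtration dimension at most $d$, with equality for some $j$. Take the largest such $j$, and a Weyl module $\Delta$ with $\Ext^d(\Delta,N_j)\neq0$. In
\[ \Ext^d(\Delta,K_j)\to\Ext^d(\Delta,N_j)\to\Ext^d(\Delta,X_j), \]
the first map is onto because $\Ext^{d+1}(\Delta,K_{j-1})=0$. The second is injective because $\Ext^d(\Delta,N_{j+1})=0$. So $\pi$ is nonzero on $\Ext^d(\Delta,-)$. By the K\"unneth formula and the factorization above, $\Ext^{2d}(\Delta\boxtimes\Delta,K)\neq0$. This is impossible, as $2d\geq2$.

Hence $\ker y$ has a good filtration, and so does $\im y$. The hypothesis also holds for $(X^*,y^*)$, so $\coker y$ and $\im y$ have Weyl filtrations. By (F2), the inclusions of $\ker y$ and $\im y$ in $X$ both split.
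\end{proof}

\begin{cor}\label{dots}
Let $L$ be a restricted simple $GL_r$-module, where $2r\leq N$. Then the dot is $\St$-split on $F_0L$.
\end{cor}

\begin{proof}
Let $L'$ be the twist of $L$ by the inverse transpose automorphism. Choose $c\equiv2(1-r)$ modulo $p$ such that $(L'\otimes\det^c)\boxtimes L$ is level $0$ of a restricted simple $GL_{2r}$-module. By Lemma \ref{shapA}, level $1$ of this module has a summand which is, up to the twists, the image of $y\otimes1+1\otimes y$ on $F_0L\boxtimes F_0L$. This summand becomes tilting on tensoring with $\St\boxtimes\St$. Now apply Lemma \ref{double} to the tilting module $\St\otimes F_0L$.
\end{proof}

\subsection{Powers of a Chern class}

Put $n=2q$. Let $e_1=y_1+y_2$ and $e_2=y_1y_2$, acting on the $GL_n$-modules $F_0^2\St$ and $F_0^{(2)}\St$.

\begin{lem}\label{power}
The endomorphism $e_2^q$ of $F_0^{(2)}\St$ is $\St$-split.
\end{lem}

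\begin{proof}
We claim that $y_1$ is $\St$-split on $e_2^mF_0^2\St$ for $0\leq m<q$. For $m=0$, this follows from Corollary \ref{dots} applied to $\St$.

Let $m\geq1$, and consider the $GL_{m+n}$-module
\[ L^+=L\big((p-1)(\rho-\epsilon_1-\dots-\epsilon_m)\big). \]
As $2(m+n)\leq6q-2$, the dot is $\St$-split on $F_0L^+$. We use the notation of Lemma \ref{shapA}. Level $0$ of $L^+$ is $N_0=N'\boxtimes\St$, where $N'=\St\otimes\det^{(p-1)(n-1)}$.

By the tensor identity, $Z(N_0)\otimes(V'\oplus V)$ has the submodule $Z(N_0\otimes V')$, with quotient $Z(N_0\otimes V)$. On the submodule, $\Omega$ is induced by the corresponding operator for $GL_m$, and has the single eigenvalue $2-m-n$. On the quotient it is induced by the operator for $GL_n$ minus $m$, and has the single eigenvalue $1-m-n$. Therefore
\[ F_0Z(N_0)\cong Z(N_1),\qquad\text{where }N_1=N'\boxtimes F_0\St, \]
and the dot is induced by the dot $y_1$ of $F_0\St$. Dually, $F_0Z'(N_0)\cong Z'(N_1)$.

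It follows that $F_0L^+$ is the image of $S\circ Z(\vartheta)$ for some $\vartheta\in\End(N_1)=\kk[y_1]/(y_1^n)$. By (T3), the dot has nilpotency order $n-m$ on $F_0L^+$. So $\vartheta$ is $y_1^m$ times a unit.

By Lemma \ref{shapA}, level $1$ of $F_0L^+$ has as a summand the image of $(\eta+y_2)y_1^m$ on $(N'\otimes V'^*)\boxtimes F_0^2\St$. Here $\eta$ is the nilpotent part of $\Omega'$, and the eigenvalues $n-1$ of $\Omega'$ and $1-n$ of $\Omega''$ have cancelled. By (T3) for the dual, $\eta$ has a Jordan block of size $m$. On this block, the matrix $\eta+y_2$ is equivalent over $\kk[y_2]$ to $\operatorname{diag}(1,\dots,1,y_2^m)$. Thus $e_2^mF_0^2\St$, with the operator $y_1$, is a summand of $F_0L^+$, with its dot, over $GL_n$. This proves the claim.

By (T2), $F_0^2\St$ is a sum of two copies of $F_0^{(2)}\St$, on which $y_1$ acts by the matrix
\[ \begin{pmatrix}0&-e_2\\1&e_1\end{pmatrix}. \]
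This matrix is equivalent to $\operatorname{diag}(1,e_2)$. So $e_2$ is $\St$-split on $e_2^mF_0^{(2)}\St$ for $0\leq m<q$. Composing the resulting split surjections, and likewise the split inclusions, gives the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

Take $k=n=2q$ in Chapter \ref{model}, and replace the initial $0^{(3)}$ of the word \eqref{word} by $0^{(2)}0$. The corresponding variety is the bundle $\mathcal G\to Y$ of planes in $V_3$. It has dimension $2q+1$, and $e_1,e_2$ are the Chern classes of the dual of the tautological plane.

Since $\St$ is a summand of $\St\otimes\St^*\otimes\St$, the functor $X\mapsto\cS(X\otimes V^{\otimes d})$ is a summand of an additive functor of $\St\otimes X$. By Lemma \ref{power} and Proposition \ref{geom}, multiplication by $e_2^q$ is therefore a split endomorphism of the $S_k$-module $A^*(\mathcal G)$. Choose $\psi$ with $e_2^q\psi e_2^q=e_2^q$. Passing to a homogeneous component, we may assume that $\psi$ has degree $-2q$.

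The space $A^1(\mathcal G)$ has basis $e_1,u,D_1,\dots,D_k$. Pushing forward to $Y$ sends $e_2^q$ and $e_2^qe_1$ to the Schur polynomials $s_{(q-1,q-1)}$ and $s_{(q,q-1)}$ in $y_1,y_2,y_3$. Their values are as follows.
\[
\begin{array}{c|ccc}
 &(1,1,1)&(1,1,0)&(1,0,0)\\ \hline
s_{(q-1,q-1)}&q(q+1)/2&1&0\\
s_{(q,q-1)}&q(q+2)&2&0
\end{array}
\]
So \eqref{integral} gives
\[ \int_{\mathcal G}e_2^qD_i=1,\qquad\int_{\mathcal G}e_2^qD=k,\qquad\int_{\mathcal G}e_2^qu=\frac{q(q+1)}2-k,\qquad\int_{\mathcal G}e_2^qe_1=q(q+2)-2k. \]

The first integral shows that $e_2^q\neq0$, and hence that $\psi(e_2^q)=1$. Thus $\psi:A^{2q}(\mathcal G)\to A^0(\mathcal G)$ is an invariant functional which is nonzero on $e_2^q$. By Poincar\'e duality, it is the pairing with an invariant element of $A^1(\mathcal G)$, that is, with a combination of $D$, $u$ and $e_1$. But the other three integrals are divisible by $p$.

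This contradiction proves the first assertion of Theorem \ref{main2} for $GL_N$, and hence for $SL_N$. The second assertion is part of Corollary \ref{tmc} below. \hfill$\square$

\section{Consequences of the Main Theorems}\label{consequences}

\begin{cor}
The Humphreys--Verma conjecture fails in characteristic $2$ in types $E_6$, $E_7$ and $E_8$.
\end{cor}

\begin{proof}
By Lemma \ref{levi}, the conjecture for $G$ implies the conjecture for the derived group of each maximal Levi subgroup. Now apply Theorem \ref{main1}.
\end{proof}

\begin{cor}\label{tmc}
Suppose that $G$ has a Levi subgroup of type $A_{N-1}$, with $N$ as in Theorem \ref{main2}. Then the tilting module conjecture fails for $G$. In particular, for each prime $p$ it fails in every classical type of large enough rank.
\end{cor}

\begin{proof}
We recall why the conjecture implies that $\St\otimes L(\lambda)$ is tilting for restricted $\lambda$; this implication is due to Kildetoft and Nakano \cite{KN}. Let $X$ be tilting. Under the conjecture, Donkin's tensor product formula \cite[II.E.9]{Jan} gives
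\[ \St\otimes X=\bigoplus_\mu Q(\mu)\otimes X_\mu^{(1)}, \]
with $\mu$ restricted and each $X_\mu$ tilting. Hence, for $i>0$,
\[ \Ext^i_G(X,\St\otimes L(\lambda))=\Ext_G^i(X_\lambda,\kk)=0. \]
Weyl modules have finite coresolutions by tilting modules, so $\St\otimes L(\lambda)$ has a good filtration. This property passes to Levi subgroups, and so it contradicts the first assertion of Theorem \ref{main2}.
\end{proof}

For these groups, some $T(2(p-1)\rho+w_0\lambda)$ is strictly larger than $Q(\lambda)$. The identification of characters behind the formula of \cite{RW21} therefore cannot be extended to all primes, even in type $A$. Simple characters are still determined by tilting characters, but by the less direct procedure of Sobaje \cite{Sob}.

\begin{rem}
We have not decided the Humphreys--Verma conjecture in type $A$ or in odd characteristic. All of our examples have $p<h$, so they leave both conjectures open in the range $h\leq p<2h-4$.
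\end{rem}

\begin{thebibliography}{BNPS3}

\bibitem[AJS]{AJS} H.~H. Andersen, J.~C. Jantzen and W. Soergel. Representations of quantum groups at a $p$th root of unity and of semisimple groups in characteristic $p$: independence of $p$. \emph{Ast\'erisque} 220 (1994).

\bibitem[AS]{AS} T. Arakawa and T. Suzuki. Duality between $\mathfrak{sl}_n(\C)$ and the degenerate affine Hecke algebra. \emph{J. Algebra} 209 (1998).

\bibitem[Bal]{Bal} J.~W. Ballard. Injective modules for restricted enveloping algebras. \emph{Math. Z.} 163 (1978).

\bibitem[BNPS1]{BNPS1} C.~P. Bendel, D.~K. Nakano, C. Pillen and P. Sobaje. Counterexamples to the tilting and $(p,r)$-filtration conjectures. \emph{J. Reine Angew. Math.} 767 (2020).

\bibitem[BNPS2]{BNPS2} C.~P. Bendel, D.~K. Nakano, C. Pillen and P. Sobaje. On Donkin's tilting module conjecture II: counterexamples. \emph{Compos. Math.} 160 (2024).

\bibitem[BNPS3]{BNPS3} C.~P. Bendel, D.~K. Nakano, C. Pillen and P. Sobaje. On Donkin's tilting module conjecture III: new generic lower bounds. \emph{J. Algebra} (2024).

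\bibitem[BK1]{BK1} J. Brundan and A. Kleshchev. On translation functors for general linear and symmetric groups. \emph{Proc. London Math. Soc.} 80 (2000).

\bibitem[BK2]{BK2} J. Brundan and A. Kleshchev. Blocks of cyclotomic Hecke algebras and Khovanov--Lauda algebras. \emph{Invent. Math.} 178 (2009).

\bibitem[CR]{CR} J. Chuang and R. Rouquier. Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification. \emph{Ann. of Math.} 167 (2008).

\bibitem[DPS]{DPS} F. De Mari, C. Procesi and M.~A. Shayman. Hessenberg varieties. \emph{Trans. Amer. Math. Soc.} 332 (1992).

\bibitem[Don]{Don} S. Donkin. On tilting modules for algebraic groups. \emph{Math. Z.} 212 (1993).

\bibitem[Fel]{Fell} T. Fell. The diagrammatic spherical category. arXiv:2512.24541.

\bibitem[Ful]{Ful} W. Fulton. \emph{Introduction to Toric Varieties}. Princeton University Press, 1993.

\bibitem[Gre]{Green} J.~A. Green. \emph{Polynomial Representations of $GL_n$}. Lecture Notes in Math. 830, Springer, 1980.

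\bibitem[HV]{HV} J.~E. Humphreys and D.~N. Verma. Projective modules for finite Chevalley groups. \emph{Bull. Amer. Math. Soc.} 79 (1973).

\bibitem[Jan1]{Jan80} J.~C. Jantzen. Darstellungen halbeinfacher Gruppen und ihrer Frobenius-Kerne. \emph{J. Reine Angew. Math.} 317 (1980).

\bibitem[Jan2]{Jan} J.~C. Jantzen. \emph{Representations of Algebraic Groups}, second edition. Amer. Math. Soc., 2003.

\bibitem[KN]{KN} T. Kildetoft and D.~K. Nakano. On good $(p,r)$-filtrations for rational $G$-modules. \emph{J. Algebra} 423 (2015).

\bibitem[KM]{KM} A. Kleshchev and R. Muth. Imaginary Schur--Weyl duality. \emph{Mem. Amer. Math. Soc.} 245 (2017).

\bibitem[RW1]{RW21} S. Riche and G. Williamson. A simple character formula. \emph{Ann. H. Lebesgue} 4 (2021).

\bibitem[RW2]{RW22} S. Riche and G. Williamson. Smith--Treumann theory and the linkage principle. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 136 (2022).

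\bibitem[Rou]{Rou} R. Rouquier. 2-Kac--Moody algebras. arXiv:0812.5023.

\bibitem[Sob]{Sob} P. Sobaje. On character formulas for simple and tilting modules. \emph{Adv. Math.} 369 (2020).

\bibitem[Tym]{Tym} J. Tymoczko. Permutation actions on equivariant cohomology of flag varieties. \emph{Contemp. Math.} 460 (2008).

\bibitem[VV]{VV} M. Varagnolo and E. Vasserot. Canonical bases and KLR-algebras. \emph{J. Reine Angew. Math.} 659 (2011).

\bibitem[Wil]{Wil} G. Williamson. On torsion in the intersection cohomology of Schubert varieties. \emph{J. Algebra} 475 (2017).

\end{thebibliography}
\end{document}
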